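\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem}
\setlist[enumerate]{label={\rm(\roman*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathrm D}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathsf d}
\newcommand{\K}{\mathcal K}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\im}{Im}

\title{The exact modulus of continuity for the prescribed Jacobian equation and a substitute for Lang's Flat Chain Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

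\begin{document}
\maketitle

\begin{abstract}
Let $d\geq2$. We prove that every positive function on $[0,1]^d$ with modulus of continuity $O(\omega)$ is the Jacobian of a Lipschitz map if and only if
\[
\int_0\frac{\omega(t)}{t\log\log(1/t)}\,dt<\infty .
\]
In that case there is a biLipschitz solution, which for data of integral one can be taken to fix the boundary. In particular, Dini's condition is not the threshold. Sums of Jacobians behave differently. The square Dini condition suffices for a function to be a sum of $2^{d-1}$ Jacobians of Lipschitz maps, and this is optimal up to a factor $\log\log(1/t)$, even for infinite sums. We deduce that every top-dimensional metric current in the sense of Lang is the sum of an integrable function and an element of the Besov space $B^0_{1,2}$. The exponent $2$ cannot be lowered.
\end{abstract}

\section{Introduction}

This paper determines how continuous a positive function $\rho$ must be for the \emph{prescribed Jacobian equation}
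\begin{equation}\label{E:J}
\det\D\pi=\rho\quad\text{a.e.\ on }Q=[0,1]^d
\end{equation}
to have a Lipschitz solution. The answer is an integral condition on the modulus of continuity which is strictly weaker than Dini's (Theorem \ref{T:one}).

Our starting point is the work of Tak\'a\v{c} \cite{Tak}. He disproved Lang's Flat Chain Conjecture by way of showing that some bounded functions are not even infinite sums of Jacobians of Lipschitz maps. We find that the threshold for sums is much lower than for a single Jacobian (Theorem \ref{T:sum}). This gives a positive statement, with an optimal exponent, which takes the place of Lang's conjecture in the top dimension (Theorem \ref{T:cur}). Throughout the paper, $d\geq2$.

\subsection{Lipschitz regularity of the prescribed Jacobian equation}

A \emph{modulus} is a continuous, concave, strictly increasing function $\omega\colon[0,\infty)\to[0,\infty)$ with $\omega(0)=0$. In examples we specify $\omega$ only near $0$. We write $\rho\in C^\omega(Q)$ if $|\rho(x)-\rho(y)|\leq C\omega(|x-y|)$ for some constant $C$, and we set
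\[
I_p(\omega)=\int_0^{1/10}\frac{\omega(t)^p}{t\log\log(1/t)}\,dt,\qquad p=1,2.
\]

Equation \eqref{E:J} was solved for smooth positive data by Moser \cite{Mo}, and for H\"older data, with the expected gain of one derivative, by Dacorogna and Moser \cite{DM}. For continuous data Rivi\`ere and Ye \cite{RY} found H\"older solutions. Burago and Kleiner \cite{BK} and McMullen \cite{McM} showed that biLipschitz solutions need not exist for bounded positive data, and the example in \cite{BK} can be taken continuous. This obstruction was refined in \cite{DKK,DK,Tak}. Lipschitz solutions do exist for relaxed problems, such as the planar Jacobian inequality \cite{FK} and Lusin-type problems for singular measures \cite{DeMM}.

Constructions which correct the Jacobian one dyadic scale at a time, as in \cite{RY} and, at large scales, \cite{BK2}, multiply the Lipschitz constant by $1+C\omega(2^{-k})$ at the $k$-th step. They lead to Dini's condition $\int_0^1\omega(t)\,dt/t<\infty$. We are not aware of an earlier existence theorem for a non-Dini modulus, or of a necessary and sufficient condition. Our main result provides one.

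\begin{theorem}\label{T:one}
For a modulus $\omega$ the following statements are equivalent.
\begin{enumerate}
\item For every positive $\rho\in C^\omega(Q)$ with $\int_Q\rho=1$, equation \eqref{E:J} is solved by a biLipschitz homeomorphism $\pi\colon Q\to Q$ which is the identity on $\partial Q$.
\item For every positive $\rho\in C^\omega(Q)$, equation \eqref{E:J} has a Lipschitz solution $\pi\colon Q\to\R^d$.
\item $I_1(\omega)<\infty$.
\end{enumerate}
\end{theorem}

For example, if $\omega(t)=(\log\frac1t)^{-1}(\log\log\frac1t)^{-\beta}$, the statements hold exactly when $\beta>0$. Dini's condition requires $\beta>1$.

The iterated logarithm arises as follows. Suppose the Jacobian has to be corrected by $\e$ over a range of scales of ratio $\Lambda$. Integrating in one variable at a time gives a correction whose derivative has diagonal entries $O(\e)$ and off-diagonal entries $O(\e\Lambda)$. We choose the variables locally, along the principal directions of the map built so far. The off-diagonal entries then change the norm of the derivative only to second order. Hence a range with $\Lambda=\e^{-1/2}$ costs no more than a single dyadic scale.

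Conversely, a range with $\Lambda=\e^{-C}$ is enough to force a cost $c\e$. To prove this we follow maximally stretched segments through thin tubes, an idea taken from \cite{BK,McM}. The new point is a gain which is linear in $\e$. It is obtained by using tubes in all directions, so that a row of the derivative is controlled together with a column.

\subsection{Sums of Jacobians}

Tak\'a\v{c} \cite{Tak} introduced the linearised equation
\begin{equation}\label{E:lin}
\sum_i f_i\det\D\pi_i=\rho\ \text{ a.e.\ on }Q,\qquad
\sum_i\max\{\|f_i\|_\infty,\Lip(f_i)\}\prod_{j=1}^d\Lip(\pi_i^j)<\infty,
\end{equation}
and proved that it has no solution for some $\rho\in L^\infty(Q)$.

\begin{theorem}\label{T:sum}
Let $\omega$ be a modulus.
\begin{enumerate}
\item If $\int_0^1\omega(t)^2\,dt/t<\infty$, then every $\rho\in C^\omega(Q)$ is a sum of $2^{d-1}$ Jacobians of Lipschitz maps $Q\to\R^d$.
\item If $I_2(\omega)=\infty$, then \eqref{E:lin} has no solution for some $\rho\in C^\omega(Q)$.
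\end{enumerate}
\end{theorem}

For $\omega(t)=(\log\frac1t)^{-\alpha}$, one Jacobian therefore represents all positive data exactly when $\alpha>1$. Sums of Jacobians do so exactly when $\alpha>1/2$, and in the plane two terms are then enough.

To prove (i) we write $\rho$ as the imaginary part of the Jacobian of a map into $\mathbb C^d$. If $S$ is real and symmetric, then $I+iS$ is unitary up to second order, while its determinant has argument $\tr S$ to first order. This is the familiar linearisation of the phase of a Lagrangian plane \cite{HL}. Square summability enters as it does for complex Riesz products \cite{Zy} and for the biLipschitz parametrisations of Toro \cite{To}.

The equation $\dv V=\rho$ also lacks Lipschitz solutions in general \cite{Pr,McM}, and the relation between linear and multilinear non-regularity is left open in \cite{Tak}. Every divergence of a Lipschitz field is a sum of $d$ Jacobians of Lipschitz maps. The converse fails.

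\begin{corollary}\label{C:div}
There is a Lipschitz map $Q\to\R^d$ whose Jacobian is not the divergence of any Lipschitz vector field on $Q$.
\end{corollary}

\subsection{Metric currents and further discussion}

Ambrosio and Kirchheim \cite{AK} conjectured that compactly supported metric $k$-currents of finite mass in $\R^d$ are flat chains. This holds for $k=1$ \cite{Sch} and $k=d$ \cite{DR}, and has recently been disproved for $2\leq k<d$ \cite{ABMT}. Lang \cite{La} asked the same question without the assumption of finite mass. For $k=d$ his conjecture says that the distribution $\tilde T$ induced by a metric $d$-current $T$ on $Q$ is an integrable function. By \cite{Tak} this is false, and the question becomes how far from $L^1$ the distribution $\tilde T$ can be.

Recall that $u\in B^0_{1,q}$ if the $L^1$ norms of the Littlewood--Paley pieces of $u$ form an $\ell^q$ sequence. We take these spaces over a torus containing $Q$; see Subsection \ref{SS:LP}.

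\begin{theorem}\label{T:cur}
Every metric $d$-current $T$ on $Q$ satisfies $\tilde T\in L^1+B^0_{1,2}$. There is a metric $d$-current $T$ on $Q$ such that $\tilde T\notin L^1+B^0_{1,q}$ for every $1\leq q<2$.
\end{theorem}

Two questions are not settled here. A factor $\log\log(1/t)$ separates the two parts of Theorem \ref{T:sum}, and we do not prove an analogue of Theorem \ref{T:cur} for currents of dimension less than $d$.

\subsection{Structure of the paper}

Section \ref{S:prel} contains notation and standard facts. In Section \ref{S:exist} we construct biLipschitz solutions. In Section \ref{S:non} we construct one density which gives all the negative results, completing the proofs of Theorem \ref{T:one} and Theorem \ref{T:sum}(ii). Section \ref{S:sum} proves Theorem \ref{T:sum}(i) and Corollary \ref{C:div}, and Section \ref{S:cur} proves Theorem \ref{T:cur}.

\section{Preliminaries}\label{S:prel}

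For a matrix $A$, we write $|A|$ for the Hilbert--Schmidt norm and $\|A\|$ for the operator norm. The latter notation is also used for bilinear maps. We fix an even smooth kernel $\eta\geq0$ of integral one, supported in the unit ball, and put $\eta_s(x)=s^{-d}\eta(x/s)$. Unless stated otherwise, $C$ and $c$ are positive constants depending only on $d$.

\subsection{Moduli}

Let $\omega$ be a modulus. By concavity, $\omega(t)/t$ is non-increasing. For all large $n$ define $t_n\leq 1$ and $m_n$ by
\[
\omega(t_n)=2^{-n},\qquad m_n=\log_2(t_{n-1}/t_n).
\]
Concavity gives $m_n\geq1$.

\begin{lemma}\label{L:mod}
For $p=1,2$, we have $I_p(\omega)<\infty$ if and only if $\sum_n2^{-pn}m_n/n<\infty$.
\end{lemma}

\begin{proof}
The series converges if and only if $\int_0\frac{\omega^p}{\log(1/\omega)}\frac{dt}t$ does. The functions $\omega^p/\log(1/\omega)$ and $\omega^p/\log\log(1/t)$ increase with $t$ near $0$. If either is integrable against $dt/t$, it is therefore $O(1/\log\frac1t)$, and so $\omega(t)\leq(\log\frac1t)^{-1/3}$ for small $t$. In that case the two functions are comparable wherever $\omega(t)\geq(\log\frac1t)^{-2}$. The remaining values of $t$ contribute a finite amount to both integrals.
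\end{proof}

\subsection{Determinants}

If maps with bounded Lipschitz constants converge locally uniformly, their Jacobians converge weak$^*$ in $L^\infty$ \cite[Theorem 2.16]{AFP}. We need the following standard quantitative form.

\begin{lemma}\label{L:det}
Let $k\geq1$, let $\zeta$ be a compactly supported Lipschitz function on $\R^k$, and let $\pi,\kappa$ be $L$-Lipschitz maps into $\R^k$, defined near $\operatorname{spt}\zeta$. Then
\[
\Big|\int\zeta\,(\det\D\pi-\det\D\kappa)\Big|\leq kL^{k-1}\|\D\zeta\|_{L^1}\sup_{\operatorname{spt}\zeta}|\pi-\kappa|.
\]
\end{lemma}

\begin{proof}
By mollification we may assume that the maps are smooth. Replacing one component at a time writes the integral as a sum of $k$ terms $\pm\int\zeta\,d(\pi^i-\kappa^i)\wedge\alpha_i$, where $\alpha_i$ is a product of $k-1$ differentials of components. Since $\alpha_i$ is closed, such a term equals $\mp\int(\pi^i-\kappa^i)\,d\zeta\wedge\alpha_i$.
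\end{proof}

\subsection{Metric currents}\label{SS:cur}

A \emph{metric $d$-current on $Q$} is a multilinear functional $T(f,\pi)=T(f,\pi^1,\dots,\pi^d)$ of Lipschitz functions on $Q$ with two properties. It is continuous under pointwise convergence of sequences with bounded Lipschitz constants, and it vanishes if some $\pi^j$ is constant near $\operatorname{spt}f$. No bound on the mass is assumed. We put $\tilde T(\varphi)=T(\varphi,x^1,\dots,x^d)$.

Let $\K$ be the set of pairs $(f,\pi)$ with $\|f\|_\infty\leq1$, $\Lip(f)\leq1$, $\Lip(\pi^j)\leq1$ for all $j$, and $\pi(0)=0$. It is compact in the uniform metric. We use three known facts; see \cite[Proposition 2.6, Theorem 5.5]{La} and \cite[Section 3]{Tak}.
\begin{enumerate}
\item For $u\in L^1(Q)$, the formula $T_u(f,\pi)=\int_Quf\det\D\pi$ defines a metric $d$-current.
\item $T(f,\pi)=\tilde T(f\det\D\pi)$ whenever $f$ and $\pi$ are smooth.
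\item Restriction to $\K$ identifies the metric $d$-currents on $Q$ with a closed subspace $\mathbb P_d$ of $C(\K)$.
\end{enumerate}

\subsection{Littlewood--Paley pieces}\label{SS:LP}

Let $\mathbb T=\R^d/4\Z^d$. Distributions compactly supported in $(-1,2)^d$ are identified with their periodisations. Fix a smooth radial function $\varphi$, equal to $1$ for $|\xi|\leq\frac12$ and to $0$ for $|\xi|\geq1$. Let $S_k$ be the operator on $\mathbb T$ which multiplies $e^{i\xi\cdot x}$ by $\varphi(2^{-k}\xi)$. Put $P_0=S_0$, which is the mean value, and $P_k=S_k-S_{k-1}$ for $k\geq1$. These operators are uniformly bounded on $L^1$ and $L^\infty$. For $k\geq1$, the spectrum of $P_kg$ lies in $\{2^{k-2}\leq|\xi|\leq2^k\}$. The Banach spaces $B^0_{1,q}$ and $X=L^\infty\cap B^0_{\infty,2}$ are defined by the norms
\[
\|u\|_{B^0_{1,q}}=\Big(\sum_k\|P_ku\|_{L^1}^q\Big)^{1/q},\qquad
\|g\|_X=\|g\|_\infty+\Big(\sum_k\|P_kg\|_\infty^2\Big)^{1/2}.
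\]
A function $\rho\in C^\omega(Q)$ extends to $\mathbb T$ by even reflections, with the same modulus. For $k\geq1$ the kernel of $P_k$ is a rescaled Schwartz function of mean zero, and $\omega(at)\leq(1+a)\omega(t)$. Hence
\begin{equation}\label{E:LP}
\|P_k\rho\|_\infty\leq C(\rho)\,\omega(2^{-k}).
\end{equation}

\section{BiLipschitz solutions beyond Dini's condition}\label{S:exist}

In this section we prove that (iii) implies (i) in Theorem \ref{T:one}. Fix $\omega$ with $I_1(\omega)<\infty$ and a positive $\rho\in C^\omega(Q)$ of integral one. The letter $K$ denotes constants depending only on $d,\omega,\rho$. We put $\Omega=(0,1)^d$ and $\dd(x)=\dist(x,\partial Q)$. A smooth diffeomorphism of $\Omega$ is \emph{admissible} if it extends continuously to $Q$ by the identity on $\partial Q$.

\subsection{Three classical tools}

The first lemma is the usual proof of the Poincar\'e lemma with compact support. Note that its last bound does not involve $\Lambda$.

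\begin{lemma}\label{L:tri}
Let $P$ be an open cube of side $r$ with edges parallel to an orthonormal basis $e_1,\dots,e_d$, and let $\Lambda\geq1$. Suppose $g\in C_c^\infty(P)$ has integral zero and $|\D^kg|\leq a(\Lambda/r)^k$ for $k=0,1,2$. Then there is $V\in C_c^\infty(P;\R^d)$ with $\dv V=g$ and
\[
|\D^kV|\leq Car(\Lambda/r)^k\quad(k=0,1,2),\qquad
|\langle\partial_{e_i}V,e_i\rangle|\leq Ca\quad(i=1,\dots,d).
\]
\end{lemma}

\begin{proof}
We may assume $P=(0,1)^d$. Fix $\beta\in C_c^\infty(0,1)$ of integral one. Put $g_0=g$ and $g_i=\beta(x_i)\int_0^1g_{i-1}\,dx_i$, so that $g_d=0$. The functions $V^i=\int_0^{x_i}(g_{i-1}-g_i)\,dx_i$ have compact support in $P$ and satisfy $\partial_iV^i=g_{i-1}-g_i$. All the assertions follow from these formulas.
\end{proof}

Next we localise away from the boundary, as in \cite{DRS}. Let $\mathcal W$ consist of the cube $[\frac14,\frac34]^d$ and, for each $k\geq3$, the closed dyadic cubes in $Q$ of side $2^{-k}$ at distance $2^{-k}$ from $\partial Q$. These cubes tile $\Omega$. Write $\ell_R$ for the side of $R\in\mathcal W$. The concentric cubes $\frac54R$ have bounded overlap, and $\dd$ is comparable to $\ell_R$ on $\frac54R$.

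\begin{lemma}\label{L:Whitney}
We have $\rho-1=\sum_{R\in\mathcal W}f_R$ on $\Omega$, where $f_R$ is supported in $\frac98R$, has integral zero, and satisfies $|f_R(x)-f_R(y)|\leq K\omega(|x-y|/\ell_R)$ for all $x,y\in\R^d$.
\end{lemma}

\begin{proof}
Each non-central cube touches a cube of the previous generation; choose one and call it the parent. All descendants of $R$ lie within distance $C\ell_R$ of $R$. Take a smooth partition of unity $\theta_R$ with supports in $\frac98R$ and $|\D\theta_R|\leq C/\ell_R$. Let $\mu_R$ be the sum of $\int\theta_{R'}(\rho-1)$ over $R'=R$ and all descendants $R'$ of $R$. Then $|\mu_R|\leq K\ell_R^d$, and $\mu_R=0$ for the central cube.

For $R$ with parent $\hat R$, choose a smooth $\beta_R$ of integral one, supported in $\frac98R\cap\frac98\hat R$, with $|\D\beta_R|\leq C\ell_R^{-d-1}$. Set
\[
f_R=\theta_R(\rho-1)-\mu_R\beta_R+\sum_{R'\text{ a child of }R}\mu_{R'}\beta_{R'},
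\]
omitting the middle term for the central cube. These functions have integral zero and sum to $\rho-1$. They are bounded by $K$, and their increments are at most $K(|x-y|/\ell_R+\omega(|x-y|))$. The required estimate follows because $t\leq K\omega(t)$ for $t\leq1$.
\end{proof}

The third tool is Moser's flow \cite{Mo}.

\begin{lemma}\label{L:Moser}
Let $\sigma_0,\sigma_1$ be smooth functions on $\Omega$ with a positive lower bound. Let $V$ be a smooth field with $\dv V=\sigma_1-\sigma_0$ and $V/\dd$ bounded. Let $\psi_t$, $0\leq t\leq1$, be the flow of
\[
W_t=V/\big(t\sigma_0+(1-t)\sigma_1\big).
\]
Then $\psi_1$ is admissible and $(\sigma_0\circ\psi_1)\det\D\psi_1=\sigma_1$.
\end{lemma}

\begin{proof}
If $|W_t|\leq A\dd$, then $\dd$ changes by at most a factor $e^A$ along a trajectory. So the flow exists in both directions and $|\psi_t(x)-x|\leq Ae^A\dd(x)$. The density $\sigma^t=t\sigma_0+(1-t)\sigma_1$ solves $\partial_t\sigma^t+\dv(\sigma^tW_t)=0$. Hence $(\sigma^t\circ\psi_t)\det\D\psi_t$ does not depend on $t$.
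\end{proof}

We shall estimate the flow by applying Gronwall's inequality to
\begin{equation}\label{E:var}
\begin{aligned}
\partial_t\D\psi_t&=\D W_t(\psi_t)\,\D\psi_t,\\
\partial_t\D^2\psi_t&=\D W_t(\psi_t)\,\D^2\psi_t+\D^2W_t(\psi_t)[\D\psi_t,\D\psi_t].
\end{aligned}
\end{equation}

\subsection{Correcting many scales at once}

Let $n_0\geq4$ be large. The constants $K$ will not depend on $n_0$. For each $n\geq n_0$, divide $[t_n,t_{n-1}]$ into $\lceil2m_n/n\rceil$ intervals of equal logarithmic length. List all the endpoints as $r_0>r_1>\cdots$. Put $\Lambda_j=r_j/r_{j+1}$, and put $\e_j=2^{-n}$ if $[r_{j+1},r_j]\subset[t_n,t_{n-1}]$. Then
\begin{equation}\label{E:scales}
\omega(r_j)\leq2\e_j,\qquad 2\leq\Lambda_j\leq\e_j^{-1/2},\qquad\sum_j\e_j<\infty .
\end{equation}
Indeed, $\log_2\Lambda_j=m_n\geq1$ if there is only one interval, and $\log_2\Lambda_j\geq n/4$ otherwise. The sum is finite by Lemma \ref{L:mod}.

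Define smooth functions on $\Omega$ by
\[
\rho_j=1+\sum_{R\in\mathcal W}f_R*\eta_{r_j\ell_R}.
\]
By Lemma \ref{L:Whitney},
\begin{equation}\label{E:rhoj}
|\rho_j-\rho|\leq K\e_j,\qquad|\D^k\rho_j|\leq K\e_j(r_j\dd)^{-k}\quad(k=1,2).
\end{equation}
In particular $\rho_j\geq\frac12\min\rho$ if $n_0$ is large. For a smooth map $\phi$ on $\Omega$ put
\[
E_j(\phi)=\sup_\Omega|\D\phi|^2+\sup_\Omega\big(r_j\dd\,\|\D^2\phi\|\big)^2 .
\]

\begin{proposition}\label{P:step}
If $n_0$ is large enough, the following holds for every $j$. Suppose $\phi$ is admissible, $\det\D\phi=\rho_j$ and $E_j(\phi)<\infty$. Then there is an admissible $\psi$ such that
\[
\det\D(\phi\circ\psi)=\rho_{j+1},\qquad E_{j+1}(\phi\circ\psi)\leq(1+K\e_j)E_j(\phi).
\]
\end{proposition}

\begin{proof}
Write $\e=\e_j$, $\Lambda=\Lambda_j$, $L=\sup|\D\phi|$ and $M=\sup r_j\dd\|\D^2\phi\|$. We shall use that $\e^2\Lambda^2\leq\e$, and that $\e\Lambda\leq2^{-n_0/2}$ and $r_j$ are small.

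\emph{Step 1: the vector field.} Fix $R\in\mathcal W$ and put $r=r_j\ell_R$. Let $\kappa(x)=x\eta(x)$ and $\kappa_s(x)=s^{-d}\kappa(x/s)$, so that $\partial_s\eta_s=-\dv\kappa_s$. Then
\[
g:=f_R*(\eta_{r/\Lambda}-\eta_r)=\dv U,\qquad U=\int_{r/\Lambda}^rf_R*\kappa_s\,ds .
\]
The kernels $\eta_{r/\Lambda}-\eta_r$ and $\kappa_s$ have mean zero, so Lemma \ref{L:Whitney} gives
\[
|\D^kg|\leq K\e(\Lambda/r)^k,\qquad|\D^kU|\leq K\e r(\Lambda/r)^k\qquad(k=0,1,2).
\]
Take a smooth partition of unity $(\vartheta_z)_{z\in r\Z^d}$, with $\vartheta_z$ supported in $B(z,dr)$ and $|\D^k\vartheta_z|\leq Cr^{-k}$ for $k\leq3$. The functions
\[
g_z=\dv(\vartheta_zU)=\vartheta_zg+\nabla\vartheta_z\cdot U
\]
sum to $g$, have integral zero, and satisfy $|\D^kg_z|\leq K\e(\Lambda/r)^k$ for $k\leq2$.

If $g_z\neq0$, apply Lemma \ref{L:tri} in the cube with centre $z$ and side $4dr$ whose edges are parallel to an orthonormal eigenbasis of $N_z=\D\phi(z)^T\D\phi(z)$. This cube lies in $\frac54R$. We obtain a field $V_z$ with $\dv V_z=g_z$. Since $N_z$ is diagonal in the chosen basis,
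\[
|\tr(N_z\D V_z)|\leq K\e L^2 .
\]
On the support of $V_z$ we also have $|\D\phi-\D\phi(z)|\leq KM$ and $|\D V_z|\leq K\e\Lambda$.

Let $V$ be the sum of these fields over all $z$ and $R$. The sum is locally finite in $\Omega$, the supports have bounded overlap, and $\dv V=\rho_{j+1}-\rho_j$. From now on let $r=r(x)=r_j\dd(x)$. We have shown that
\begin{gather}
|\D^kV|\leq K\e r(\Lambda/r)^k\qquad(k=0,1,2),\label{E:V}\\
|\tr(\D\phi^T\D\phi\,\D V)|\leq K\e L^2+K\e\Lambda LM.\label{E:trace}
\end{gather}

\emph{Step 2: the flow.} Apply Lemma \ref{L:Moser} with $\sigma_0=\rho_j$ and $\sigma_1=\rho_{j+1}$, and put $\psi=\psi_1$. Then $\det\D(\phi\circ\psi)=\rho_{j+1}$. By \eqref{E:rhoj}, the fields $W_t$ also satisfy \eqref{E:V}, and $|\D W_t-\rho_j^{-1}\D V|\leq K\e^2\Lambda$. Consequently $|\psi_t(x)-x|\leq K\e r$, and
\[
|\D W_t(\psi_t(x))-\D W_t(x)|\leq K\e^2\Lambda^2 .
\]
It now follows from \eqref{E:var} that $\D\psi=I+Y$, where
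\begin{equation}\label{E:psi}
|Y|\leq K\e\Lambda,\qquad|Y-\rho_j^{-1}\D V|\leq K\e^2\Lambda^2,\qquad\|\D^2\psi\|\leq K\e\Lambda^2/r.
\end{equation}

\emph{Step 3: the estimate.} Let $L'=\sup|\D(\phi\circ\psi)|$ and $M'=\sup r_{j+1}\dd\|\D^2(\phi\circ\psi)\|$. Fix $x$ and put $F=\D\phi(\psi(x))$. Since $|F-\D\phi(x)|\leq KM$, inequality \eqref{E:trace} holds at $x$ with $F$ in place of $\D\phi$. By \eqref{E:psi},
\[
|F(I+Y)|^2=|F|^2+2\tr(F^TFY)+|FY|^2\leq(1+K\e)L^2+K\e\Lambda LM .
\]
Young's inequality and $\e^2\Lambda^2\leq\e$ give
\begin{equation}\label{E:L}
L'^2\leq(1+K\e)L^2+\tfrac12M^2 .
\end{equation}
Both $\|\D\psi(x)\|$ and $\dd(x)/\dd(\psi(x))$ are at most $1+K\e\Lambda$. The chain rule and $\Lambda\geq2$ therefore yield
\[
M'\leq\Lambda^{-1}(1+K\e\Lambda)^3M+K\e\Lambda L\leq\tfrac23M+K\e\Lambda L .
\]
Thus $M'^2\leq\frac12M^2+K\e L^2$. Adding this to \eqref{E:L} finishes the proof.
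\end{proof}

\begin{proof}[Proof of Theorem \ref{T:one}, {\rm(iii)}$\Rightarrow${\rm(i)}]
Fix $n_0$ as in Proposition \ref{P:step}. Apply Lemma \ref{L:tri} to each function $f_R*\eta_{r_0\ell_R}$ in the interior of $\frac54R$ and add the results. This gives $V$ with $\dv V=\rho_0-1$ and $\dd^{k-1}|\D^kV|$ bounded for $k=0,1,2$. Lemma \ref{L:Moser}, with $\sigma_0=1$ and $\sigma_1=\rho_0$, gives an admissible $\phi_0$ with Jacobian $\rho_0$. By \eqref{E:rhoj} and \eqref{E:var}, $E_0(\phi_0)<\infty$.

Iterating Proposition \ref{P:step}, we obtain admissible maps $\phi_j$ with $\det\D\phi_j=\rho_j$. Since $\sum\e_j<\infty$, their derivatives are uniformly bounded. Their Jacobians are bounded below, so the derivatives of the inverses are uniformly bounded too. As $Q$ is convex, the $\phi_j$ are uniformly biLipschitz homeomorphisms of $Q$. A subsequence converges uniformly to a biLipschitz homeomorphism $\pi$ fixing $\partial Q$, and $\det\D\pi=\lim\rho_j=\rho$.
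\end{proof}

\section{Optimal non-regularity}\label{S:non}

We now build, for an arbitrary modulus $\omega$, a function $\rho\in C^\omega$ which oscillates along thin tubes placed near every segment of certain lengths.

\subsection{A pattern of thin tubes}

For a large integer $n$ put
\[
\e=2^{-n},\qquad\delta=\e^3,\qquad w=\delta^{2d},\qquad\lambda=\delta w,\qquad s=\delta\lambda .
\]
Let $\mathcal E$ be a maximal set of unit vectors with $|e\pm e'|\geq\delta$ for distinct $e,e'\in\mathcal E$. It has at most $C\delta^{1-d}$ elements. For $e\in\mathcal E$, let $\Gamma_e$ be the union of the lines parallel to $e$ through a cubic lattice of spacing $\delta$ in $e^\perp$. Let $b$ be the $1$-periodic piecewise linear function with nodes $b(0)=b(\frac12)=0$ and $b(\pm\frac14)=\pm1$. Define
\[
G_e(x)=\Big(1-\frac{\dist(x,\Gamma_e)}w\Big)_+\,b\Big(\frac{x\cdot e}\lambda\Big),\qquad
G^n=\max_{e\in\mathcal E}(G_e)_+-\max_{e\in\mathcal E}(G_e)_- .
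\]
A \emph{test tube} is a set
\[
U=\{x_0+te+x':0\leq t\leq1,\ x'\perp e,\ |x'|\leq w\},
\]
where $e\in\mathcal E$, $x_0\in\Gamma_e$ and $x_0\cdot e\in\lambda\Z$. Its \emph{test function} is $\zeta=G_e\mathbf 1_U$. Since $1/\lambda$ is an integer, $\zeta$ is $C/\lambda$-Lipschitz on $\R^d$, and $\zeta$ and $-\zeta$ have the same distribution on $U$.

\begin{lemma}\label{L:pattern}
We have $|G^n|\leq1$ and $\Lip(G^n)\leq C/\lambda$. The set $\{G^n\neq0\}$ occupies at most a fraction $C\delta^2$ of any unit ball. On every test tube, $G^n=\zeta$ outside a set of measure $C\delta|U|$.
\end{lemma}

\begin{proof}
The first assertion is clear. The fraction in the second is at most $C\delta^{1-d}(w/\delta)^{d-1}\leq C\delta^2$. For the third, the $w$-neighbourhoods of at most $C\delta^{2-2d}$ lines of other directions meet $U$. Each of these lines makes an angle at least $\delta$ with $e$, so its neighbourhood covers at most a fraction $Cw/\delta$ of $U$. The total fraction is at most $C\delta$.
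\end{proof}

On a test tube we use positively oriented orthonormal coordinates $(x_1,x')$ with $\partial_1=\partial_e$.

\begin{lemma}\label{L:tube}
Let $\pi$ be an $L$-Lipschitz map into $\R^d$, defined within distance $\delta$ of a test tube $U$, and let $\pi_s=\pi*\eta_s$. For every $v\in\R^d$,
\[
\Big|\fint_U\zeta\det\D\pi\Big|\leq\fint_U\big|\det(\partial_1\pi_s-v,\partial_2\pi_s,\dots,\partial_d\pi_s)\big|+C(d,L)(1+|v|)\delta .
\]
\end{lemma}

\begin{proof}
Here $C$ may depend on $L$. By Lemma \ref{L:det}, replacing $\pi$ by $\pi_s$ changes the left side by at most $Cs/\lambda=C\delta$. It remains to bound the contribution of $\det(v,\partial_2\pi_s,\dots,\partial_d\pi_s)$. Up to the factor $\pm|v|$, this is the Jacobian in the variables $x'$ of the projection of $\pi_s$ to $v^\perp$. By Lemma \ref{L:det} in dimension $d-1$, the function
\[
A(x_1)=\int\Big(1-\frac{|x'|}w\Big)_+\det(v,\partial_2\pi_s,\dots,\partial_d\pi_s)\,dx'
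\]
has Lipschitz constant at most $C|v|w^{d-2}$. Since $b$ has mean zero on each period,
\[
\Big|\int_0^1A(x_1)\,b(x_1/\lambda)\,dx_1\Big|\leq C|v|w^{d-2}\lambda\leq C|v|\delta|U|.\qedhere
\]
\end{proof}

\subsection{Construction of the density}

Let $n_0$ be large and put $a=6d+9$, so that $2^{-an}=\delta^{2d+3}=\delta s$ for the parameters attached to $n$. For $n\geq n_0$ let
\[
N_n=\min\Big\{4^n,\ \big(\lfloor m_n/(an)\rfloor-1\big)_+\Big\},\qquad
\ell_{n,i}=2^{-ani}\,t_{n-1}\quad(1\leq i\leq N_n).
\]
Note that $2^{-an}\ell_{n,i}\geq t_n$. Write $[t]=\max\{-1,\min\{t,1\}\}$, and define functions on $\R^d$ by
\[
u_{n,0}=0,\qquad u_{n,i}=\big[u_{n,i-1}+G^n(\cdot/\ell_{n,i})\big],\qquad
\rho=1+\sum_{n\geq n_0}2^{-n}u_{n,N_n}.
\]
Then $\frac12\leq\rho\leq\frac32$.

We call the pairs $(n,i)$ \emph{levels} and enumerate them lexicographically by $j=1,2,\dots$. The parameters of level $j$ are denoted by $\ell_j,\e_j,\delta_j,\lambda_j$, and its test tubes and test functions are those above, dilated by $\ell_j$. We have
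\begin{equation}\label{E:levels}
\ell_j\leq\delta_j,\qquad\ell_{j+1}\leq\delta_{j+1}^{2d+3}\ell_j\leq\delta_j^{2d+3}\ell_j .
\end{equation}
Moreover, for $p=1,2$,
\begin{equation}\label{E:diverge}
I_p(\omega)=\infty\quad\Longrightarrow\quad\sum_j\e_j^p=\sum_n2^{-pn}N_n=\infty .
\end{equation}
This is clear if $N_n=4^n$ infinitely often, and otherwise it follows from Lemma \ref{L:mod}.

\begin{lemma}\label{L:rho}
The function $\rho$ belongs to $C^\omega$. Every test tube $U$ of level $j$, with test function $\zeta$, satisfies $\fint_U\zeta\rho\geq c\e_j$.
\end{lemma}

\begin{proof}
Truncation is $1$-Lipschitz, so by summing a geometric series we get
\[
\Lip(u_{n,i})\leq\frac C{\lambda\ell_{n,i}}\leq\frac{C2^{-6n}}{t_n}.
\]
Let $t=|x-y|$. The terms of $\rho$ with $t_n<t$ contribute at most $C\omega(t)$ in total to $|\rho(x)-\rho(y)|$. A term with $t_n\geq t$ contributes at most $C2^{-6n}t\,\omega(t_n)/t_n\leq C2^{-6n}\omega(t)$. Hence $\rho\in C^\omega$.

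For a level $j=(n,i)$ put $\rho_j=1+\sum_{n'<n}2^{-n'}u_{n',N_{n'}}+2^{-n}u_{n,i}$, and put $\rho_0=1$. Write $\e=\e_j$ and $\delta=\delta_j$. We split $\rho$ into $\rho_{j-1}$, $\rho_j-\rho_{j-1}$ and $\rho-\rho_j$.

By \eqref{E:levels}, the oscillations of $\rho_{j-1}$ and $u_{n,i-1}$ on $U$ are at most $C\ell_j\sum_{k<j}(\lambda_k\ell_k)^{-1}\leq C\delta^2$. Since $\zeta$ has mean zero, $|\fint_U\zeta\rho_{j-1}|\leq C\delta^2$.

Let $\bar u\in[-1,1]$ be a value of $u_{n,i-1}$ on $U$. The function $\zeta([\bar u+\zeta]-\bar u)$ is non-negative, and it equals $\zeta^2$ wherever $\bar u\zeta\leq0$. Its average over $U$ is therefore at least $\frac12\fint_U\zeta^2$, which is a positive dimensional constant. By Lemma \ref{L:pattern},
\[
\fint_U\zeta(\rho_j-\rho_{j-1})\geq\e(c-C\delta).
\]

Finally, for $k>j$ the function $\rho_k-\rho_{k-1}$ is bounded by $\e_k$ and vanishes wherever the pattern of level $k$ does. By \eqref{E:levels}, $\ell_k$ is smaller than the radius of $U$. So $U$ can be covered by balls of radius $\ell_k$ of total volume at most $C|U|$. Lemma \ref{L:pattern} and $N_{n'}\leq4^{n'}$ give
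\[
\fint_U|\rho-\rho_j|\leq C\sum_{k>j}\e_k\delta_k^2\leq C\sum_{n'\geq n}4^{n'}2^{-7n'}\leq C\e^5 .
\]
For large $n_0$, the three estimates prove the lemma.
\end{proof}

\subsection{Growth of the maximal stretch}

For Section \ref{S:cur} we need to exclude continuous superpositions of Jacobians as well as sums. As in \cite{Tak}, we collect all the maps into one map with values in a Hilbert space.

\begin{proposition}\label{P:non}
Let $\rho$ be the restriction to $Q$ of the function constructed above.
\begin{enumerate}
\item If $I_1(\omega)=\infty$, then $\rho$ is neither the Jacobian of a Lipschitz map nor the divergence of a Lipschitz vector field.
\item If $I_2(\omega)=\infty$, there is no finite positive Borel measure $\nu$ on $\K$ such that
\begin{equation}\label{E:nu}
\int_Qu\rho=\int_\K T_u(f,\pi)\,d\nu(f,\pi)\qquad\text{for all }u\in L^1(Q).
\end{equation}
\end{enumerate}
\end{proposition}

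\begin{proof}
Suppose first that $\rho=\det\D h$ for a Lipschitz map $h\colon Q\to\R^d$, or that \eqref{E:nu} holds. In the second case define a Lipschitz map $h\colon Q\to L^2(\nu;\R^d)$ by $h(x)(f,\pi)=\pi(x)$. In this proof, constants may depend on $h$ and $\nu$, but not on the level.

Let $B_j$ be the closed ball concentric with $Q$ of radius $\frac12-2\ell_j$. Then $B_{j+1}$ contains the $\ell_j$-neighbourhood of $B_j$. The numbers
\[
\sigma_j=\max\big\{|h(y)-h(x)|/\ell_j:\ x,y\in B_j,\ |x-y|=\ell_j\big\}
\]
are bounded by $\Lip(h)$. We shall prove that, for large $j$,
\begin{equation}\label{E:gain}
\sigma_{j+1}-\sigma_j\geq c\e_j^p,
\end{equation}
with $p=1$ in the first case and $p=2$ in the second. By \eqref{E:diverge}, this is a contradiction.

Fix a large $j$ and drop it from $\e_j$ and $\delta_j$. Rescale the domain and all targets so that $\ell_j=1$. This preserves Jacobians and Lipschitz constants of maps, and the coefficients $f$ become $\delta$-Lipschitz. The next length $\ell'=\ell_{j+1}$ is now at most $\delta s$.

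Choose $x,y$ attaining $\sigma_j$, and a unit vector $\xi$ with $\langle h(y)-h(x),\xi\rangle=\sigma_j$. After exchanging $x$ and $y$ and changing the sign of $\xi$ if necessary, there is a test tube $U$ with $|x_0-x|\leq C\delta$ and $|e-(y-x)|\leq\delta$.

Put $H=h*\eta_s$. The difference quotients of $H$ with step $\ell'$ at points of $U$ are averages of such quotients of $h$ inside $B_{j+1}$. Their norms are therefore at most $\sigma_{j+1}$. They differ from the directional derivatives by at most $\ell'\sup\|\D^2H\|\leq C\ell'/s\leq C\delta$. Hence
\[
\|\D H\|\leq\tau:=\sigma_{j+1}+C\delta\quad\text{on }U.
\]
The function $q=\tau-\langle\partial_1H,\xi\rangle$ is thus non-negative on $U$. Integrating along the tube gives
\begin{equation}\label{E:q}
\fint_Uq\leq\sigma_{j+1}-\sigma_j+C\delta .
\end{equation}
From $|\partial_1H|\leq\tau$ and $|\D H^T\xi|\leq\tau$ we obtain
\begin{equation}\label{E:rowcol}
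|\partial_1H-\tau\xi|^2\leq2\tau q,\qquad\sum_{i\geq2}\langle\partial_iH,\xi\rangle^2\leq2\tau q .
\end{equation}

\emph{A single Jacobian.} Write the matrix with columns $\partial_1H-\tau\xi,\partial_2H,\dots,\partial_dH$ in an orthonormal basis of the target beginning with $\xi$. All its entries are bounded, and its $(1,1)$ entry is $-q$. By \eqref{E:rowcol}, the other entries of its first row and first column are $O(\sqrt q)$. Each term of the determinant contains either the $(1,1)$ entry or two of these other entries, so the determinant is $O(q)$. Lemmas \ref{L:rho} and \ref{L:tube}, with $v=\tau\xi$, give
\[
c\e\leq\fint_U\zeta\rho\leq C\fint_Uq+C\delta .
\]
Since $\delta=\e^3$, this and \eqref{E:q} prove \eqref{E:gain} with $p=1$.

\emph{A superposition.} Use \eqref{E:nu} with $u=\zeta$. Replacing each $f$ by $f(x_0)$ changes the average over $U$ by at most $C\delta$. Apply Lemma \ref{L:tube} to each $\pi$ with $v=\tau\xi(f,\pi)$, and bound the determinant by $C|\partial_1\pi_s-v|$. Integration in $\nu$, the Cauchy--Schwarz inequality and \eqref{E:rowcol} give
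\[
c\e\leq C\fint_U\|\partial_1H-\tau\xi\|_{L^2(\nu)}+C\delta\leq C\Big(\fint_Uq\Big)^{1/2}+C\delta .
\]
Together with \eqref{E:q}, this proves \eqref{E:gain} with $p=2$.

\emph{A divergence.} Suppose finally that $\rho=\dv h$ with $h$ Lipschitz. Define $\sigma_j$ using $\langle h(y)-h(x),y-x\rangle/\ell_j^2$ in place of the stretch, and choose $U$, $H$ and $\tau$ as before. The same argument shows that $q=\tau-\partial_1H^1$ is non-negative on $U$ and satisfies \eqref{E:q}. Integration by parts gives $|\fint_U\zeta\dv(h-H)|\leq C\delta$. Integration by parts in $x'$ shows that
\[
x_1\mapsto\int\Big(1-\frac{|x'|}w\Big)_+\sum_{i\geq2}\partial_iH^i\,dx'
\]
is $Cw^{d-2}$-Lipschitz. As in Lemma \ref{L:tube}, these terms contribute at most $C\delta$. Since $\fint_U\zeta\tau=0$, we again get $c\e\leq\fint_Uq+C\delta$, and hence \eqref{E:gain} with $p=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:one}]
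The implication (iii)$\Rightarrow$(i) was proved in Section \ref{S:exist}. For (i)$\Rightarrow$(ii), solve the equation with right side $\rho/\int_Q\rho$ and multiply one component by $\int_Q\rho$. Proposition \ref{P:non}(i) gives (ii)$\Rightarrow$(iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:sum}{\rm(ii)}]
After subtracting constants from the maps and normalising, each term of \eqref{E:lin} is a non-negative multiple of $f\det\D\pi$ with $(f,\pi)\in\K$, and the multiples are summable. This gives \eqref{E:nu} with an atomic measure $\nu$, contrary to Proposition \ref{P:non}(ii).
\end{proof}

\section{Sums of Jacobians and the square Dini condition}\label{S:sum}

For $\Phi\colon\R^d\to\mathbb C^d$, we write $\det\D\Phi$ for the determinant of the complex $d\times d$ matrix of partial derivatives. Split each component of $\Phi$ into its real and imaginary parts. By multilinearity, $\im\det\D\Phi$ is a sum of $2^{d-1}$ real Jacobians, the signs being absorbed into the maps. Recall the space $X$ from Subsection \ref{SS:LP}.

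\begin{theorem}\label{T:complex}
For every real $\rho\in X$ there is a Lipschitz map $\Phi\colon\R^d\to\mathbb C^d$ with
\[
\im\det\D\Phi=\rho\ \text{ a.e.},\qquad\Lip(\Phi)^d\leq C\|\rho\|_X .
\]
\end{theorem}

We first solve the equation up to a quadratic error. Let $\mathcal B_\gamma$ be the set of real $g$ with $\|g\|_X\leq\gamma$. It is convex, and it is compact and metrisable in the weak$^*$ topology of $L^\infty(\mathbb T)$.

\begin{lemma}\label{L:quadratic}
If $\gamma>0$ is small enough, then for each $g\in\mathcal B_\gamma$ there is a $2$-Lipschitz map $\Phi_g\colon\R^d\to\mathbb C^d$ with periodic derivative such that
\[
\det\D\Phi_g=1+ig+Z(g),\qquad\|Z(g)\|_X\leq C\gamma^2 .
\]
Moreover, $g\mapsto Z(g)$ is continuous for the weak$^*$ topologies.
\end{lemma}

\begin{proof}
Put $a_k=\|P_kg\|_\infty$ and $b_k=\sum_{j\leq k}2^{j-k}a_j$. Then $a_k\leq b_k$ and $\sum b_k^2\leq4\gamma^2$. For $k\geq1$ let $V_k=\nabla\Delta^{-1}P_kg$. The matrix $\D V_k$ is real and symmetric with trace $P_kg$, and
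\[
|V_k|\leq C2^{-k}a_k,\qquad|\D V_k|\leq Ca_k .
\]
Define
\[
\Phi_0(x)=\Big(1+\frac{iP_0g}d\Big)x,\qquad\Phi_k=\Phi_{k-1}+i\,\D\Phi_{k-1}V_k .
\]
The matrices $F_k=\D\Phi_k$ satisfy
\begin{equation}\label{E:F}
F_k=F_{k-1}(I+i\D V_k)+iE_k,\qquad E_k=(V_k\cdot\nabla)F_{k-1}.
\end{equation}
By induction, $F_k$ is a trigonometric polynomial with spectrum in $\{|\xi|\leq2^{k+1}\}$.

\emph{Step 1: the Lipschitz bound.} Assume that $\|F_l\|\leq2$ everywhere for $l<k$, and let $1\leq l\leq k$. Bernstein's inequality gives $|\nabla F_{l-1}|\leq C2^l$, and so
\begin{equation}\label{E:dF}
|F_l-F_{l-1}|\leq Ca_l .
\end{equation}
Now apply Bernstein's inequality to these differences. Since $F_0$ is constant, we get the better bounds $|\nabla F_{l-1}|\leq C2^lb_l$ and $|E_l|\leq Cb_l^2$. By the symmetry of $\D V_l$,
\[
\|I+i\D V_l\|=(1+\|\D V_l\|^2)^{1/2}\leq1+Ca_l^2 .
\]
Thus $\|F_l\|\leq\|F_{l-1}\|+Cb_l^2$. Summing gives $\|F_k\|\leq1+C\gamma^2\leq2$, which closes the induction. As $|\Phi_k-\Phi_{k-1}|\leq C\gamma2^{-k}$, the maps $\Phi_k$ converge uniformly to a $2$-Lipschitz map $\Phi_g$.

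\emph{Step 2: the error in $L^\infty$.} Put $J_k=\det F_k$. By \eqref{E:F},
\[
J_k=J_{k-1}(1+iP_kg)+O(b_k^2)=J_{k-1}e^{iP_kg}+O(b_k^2),
\]
and $J_0=e^{iP_0g}+O(b_0^2)$. The exponentials have modulus one, so $J_k=e^{iS_kg}+O(\gamma^2)$. Put $Z_k=J_k-1-iS_kg$. Since $|S_kg|\leq C\gamma$,
\begin{equation}\label{E:Z}
|J_k-1|\leq C\gamma,\qquad|Z_k|\leq C\gamma^2 .
\end{equation}
The functions $Z_k$ converge weak$^*$ to $Z(g)=\det\D\Phi_g-1-ig$. Hence $\|Z(g)\|_\infty\leq C\gamma^2$.

\emph{Step 3: the pieces of the error.} For $k\geq1$, the Piola identity gives
\[
J_k-J_{k-1}=\dv\int_0^1\adj\big(F_{k-1}+t(F_k-F_{k-1})\big)\,iF_{k-1}V_k\,dt .
\]
We have $\adj(F_{k-1})F_{k-1}=J_{k-1}I$ and $\dv V_k=P_kg$. By \eqref{E:dF} and \eqref{E:Z}, it follows that $Z_k-Z_{k-1}=\dv Y_k$, where
\[
Y_k=i(J_{k-1}-1)V_k+O(2^{-k}a_k^2),\qquad|Y_k|\leq C\gamma2^{-k}a_k .
\]
The spectrum of $Z_k-Z_{k-1}$ lies in $\{|\xi|\leq d2^{k+1}\}$, and $Z_0$ is constant. Therefore, for $l\geq1$,
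\[
\|P_lZ(g)\|_\infty\leq C\gamma\sum_{k\geq l-C}2^{l-k}a_k .
\]
By Young's inequality this sequence has $\ell^2$ norm at most $C\gamma^2$. The term $l=0$ is covered by Step 2.

\emph{Step 4: continuity.} Each $\Phi_k$ depends continuously on finitely many Fourier coefficients of $g$, and $\Phi_k\to\Phi_g$ uniformly in $g\in\mathcal B_\gamma$. So weak$^*$ convergence in $\mathcal B_\gamma$ implies locally uniform convergence of the maps $\Phi_g$, and hence weak$^*$ convergence of their Jacobians.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:complex}]
Fix $\gamma$, depending only on $d$, so that $\|Z(g)\|_X\leq\gamma/2$ on $\mathcal B_\gamma$. By homogeneity we may assume $\|\rho\|_X=\gamma/2$. Then $g\mapsto\rho-\im Z(g)$ maps $\mathcal B_\gamma$ continuously into itself. By the Schauder--Tychonoff theorem it has a fixed point $g$, and $\im\det\D\Phi_g=g+\im Z(g)=\rho$.
\end{proof}

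\begin{proof}[Proof of Theorem \ref{T:sum}{\rm(i)}]
By \eqref{E:LP} and the square Dini condition, the periodic extension of $\rho$ lies in $X$. Apply Theorem \ref{T:complex}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:div}]
The modulus $\omega(t)=1/\log(1/t)$ satisfies the square Dini condition, while $I_1(\omega)=\infty$. The function $\rho$ of Proposition \ref{P:non} is then a finite sum of Jacobians of Lipschitz maps, but not the divergence of a Lipschitz field. One of the summands cannot be such a divergence either.
\end{proof}

\section{Metric currents in the top dimension}\label{S:cur}

For $v\in C_c^\infty((-1,2)^d)$ put
\[
N(v)=\sup\Big\{\Big|\int v\det\D\pi\Big|:\ \pi\colon\R^d\to\R^d,\ \Lip(\pi^j)\leq1\text{ for all }j\Big\}.
\]
The following is the dual form of Theorem \ref{T:complex}.

\begin{lemma}\label{L:dual}
Every such $v$ can be written on $\mathbb T$ as $v_1+v_2$ with $\|v_1\|_{L^1}+\|v_2\|_{B^0_{1,2}}\leq CN(v)$.
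\end{lemma}

\begin{proof}
Theorem \ref{T:complex} gives $|\int v\rho|\leq CN(v)\|\rho\|_X$ for all $\rho\in C^\infty(\mathbb T)$. In particular $v=0$ if $N(v)=0$. The map $\rho\mapsto(\rho,(P_k\rho)_k)$ embeds $(C^\infty(\mathbb T),\|\cdot\|_X)$ isometrically in $C(\mathbb T)\oplus_1\ell^2(C(\mathbb T))$. By the Hahn--Banach and Riesz theorems, there are measures $\mu,\mu_k$ with
\[
v=\mu+\sum_kP_k\mu_k,\qquad\|\mu\|+\Big(\sum_k\|\mu_k\|^2\Big)^{1/2}\leq CN(v).
\]
Since $P_lP_k=0$ for $|k-l|>2$, the distribution $v'=\sum_kP_k\mu_k$ satisfies $\|v'\|_{B^0_{1,2}}\leq CN(v)$. Choose $r>0$ with $\|v-v*\eta_r\|_{L^1}\leq N(v)$, and put
\[
v_1=\mu*\eta_r+(v-v*\eta_r),\qquad v_2=v'*\eta_r.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:cur}]
Let $T$ be a metric $d$-current on $Q$, and put $v_r=\tilde T*\eta_r$ for $0<r<1$. For smooth Lipschitz $\pi\colon\R^d\to\R^d$, fact (ii) of Subsection \ref{SS:cur} gives
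\[
\int v_r\det\D\pi=\int\eta_r(y)\,T\big(1,\pi(\cdot+y)\big)\,dy .
\]
By approximation, this holds for all Lipschitz $\pi$. The functional $T(1,\cdot)$ is unchanged when constants are added to $\pi$, and $T$ is uniformly continuous on $\K$. Hence the right side tends to $T(1,\pi)$ as $r\to0$, uniformly over maps with $1$-Lipschitz components.

We can therefore choose $r_n\to0$ with $\sum_nN(v_{r_{n+1}}-v_{r_n})<\infty$. By Lemma \ref{L:dual}, the sequence $v_{r_n}$ converges in the Banach space $L^1+B^0_{1,2}$. Its distributional limit is $\tilde T$, which proves the first assertion.

For the second, take $\omega(t)=(\log\frac1t)^{-1/2}$, so that $I_2(\omega)=\infty$. Let $\rho\in C^\omega(Q)$ be the function of Proposition \ref{P:non}, extended to $\mathbb T$ by reflections. We claim that some $T\in\mathbb P_d$ satisfies
\begin{equation}\label{E:unbounded}
\sup_k|\tilde T(S_k\rho)|=\infty .
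\end{equation}
Otherwise the uniform boundedness principle gives a constant $A$ with $|\tilde T(S_k\rho)|\leq A\|T\|_{C(\K)}$ for all $T$ and $k$. Taking $T=T_u$ and letting $k\to\infty$, we get
\[
\Big|\int_Qu\rho\Big|\leq A\|T_u\|_{C(\K)}\qquad\text{for all }u\in L^1(Q).
\]
The Hahn--Banach and Riesz theorems then give \eqref{E:nu} with a finite signed measure $\nu$. Pushing its negative part forward by $(f,\pi)\mapsto(-f,\pi)$, we obtain \eqref{E:nu} with a positive measure. This contradicts Proposition \ref{P:non}(ii) and proves the claim.

Let $T$ satisfy \eqref{E:unbounded}, and suppose that $\tilde T=u_1+u_2$ with $u_1\in L^1$ and $u_2\in B^0_{1,q}$, where $1\leq q<2$. By \eqref{E:LP}, $\|P_l\rho\|_\infty\leq C(\rho)(1+l)^{-1/2}$. Hence, uniformly in $k$,
\[
|\tilde T(S_k\rho)|\leq C(\rho)\Big(\|u_1\|_{L^1}+\sum_l(1+l)^{-1/2}\|P_lu_2\|_{L^1}\Big).
\]
The right side is finite by H\"older's inequality, since the exponent conjugate to $q$ exceeds $2$. This contradicts \eqref{E:unbounded}.
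\end{proof}

\end{document}
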